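# QUASI-LONG-RANGE ORDER IN A PINNED ELASTIC MEDIUM ON THE LATTICE $\mathbb Z^3$

Claude

*Autonomous unpublished manuscript*

**Abstract**: We study the ground state of a harmonic elastic medium in $\mathbb Z^3$ whose height $\varphi_z$ at each site is pinned, modulo 1, to an independent uniform value. This is also the vortex-free XY model with infinitely strong random $p$-fold anisotropy. We prove that for all sufficiently small $q$ the correlation $E\,e^{iq(\varphi_x-\varphi_y)}$ is positive and lies between two inverse powers of $|x-y|$, with exponents of order $q^2$. For large $p$ the XY model therefore has no long range order but infinite susceptibility. This is the quasi-long-range order which defines the Bragg glass. The proof turns the ground state into a supersymmetric integral, hence into a functional of a uniform spanning tree, and controls a recursion for complex measures uniformly on all scales.

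## 0. Introduction

Larkin [La] and Imry and Ma [IM] argued that quenched pinning destroys continuous order below four dimensions. What replaces the order is a more delicate question. Aharony and Pytte [AP] proposed that magnets with random anisotropy have a phase with algebraic correlations and infinite susceptibility. For periodic elastic media, Nattermann [Nat], Korshunov [K], and Giamarchi and Le Doussal [GL] predicted that in three dimensions displacements grow logarithmically and correlations decay as a power. This state is called the Bragg glass. The evidence for it comes from replica calculations, the functional renormalization group [GL, Fe, FLW] and simulations [MMZ].

The rigorous literature bounds the order from above. Aizenman and Wehr [AW] proved absence of magnetization for continuous spins in a random field, and Dario, Harel and Peled [DHP] made this quantitative. For harmonic surfaces in periodic disorder, Dembin, Elboim, Hadas and Peled [DEHP] bound the heights in a three dimensional cube of side $L$ by $O(L^{1/4})$. We know of no published power law lower bound on the correlations of a pinned three dimensional medium. This paper proves one, together with a power law upper bound.

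The model is the random substrate model, whose planar ground states were computed in [RB]. Let $\Lambda=[-L,L]^3\cap\mathbb Z^3$ and let $\theta_z$, $z\in\Lambda$, be independent and uniform in $[0,1)$. Let $\varphi$ be the almost surely unique minimizer of

$$H(\varphi)=\tfrac12\sum_{z\sim z'}(\varphi_z-\varphi_{z'})^2,\qquad \varphi_z\in\theta_z+\mathbb Z\ \ (z\in\Lambda),\qquad \varphi_z=0\ \ (z\notin\Lambda). \tag{0.1}$$

Define

$$\mathcal C_q(x-y)=\lim_{L\to\infty}E\,e^{iq(\varphi_x-\varphi_y)},\qquad \sigma^2(x-y)=\lim_{L\to\infty}E(\varphi_x-\varphi_y)^2. \tag{0.2}$$

The spin $e^{2\pi i\varphi_z/p}$ points in one of $p$ equally spaced, randomly rotated directions. Its spin wave energy is proportional to $H$, and its two point function is $\mathcal C_{2\pi/p}$.

Our main result, Theorem 5.2, gives constants $q_0,c,C>0$ such that

$$(1+|x|)^{-Cq^2}\ \le\ \mathcal C_q(x)\ \le\ (1+|x|)^{-cq^2}\qquad\text{for all } x\in\mathbb Z^3,\ |q|\le q_0. \tag{0.3}$$

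It also shows that the Gaussian approximation $\log\mathcal C_q\approx-\frac12q^2\sigma^2$, customary in the physics literature, has a relative error which tends to zero with $q$, uniformly in $x$.

Neither a variance estimate nor a central limit theorem implies (0.3). At fixed $q$, $\mathcal C_q(x)$ is an oscillatory integral which is exponentially small in the number of scales. Such statements do not even determine its sign.

The result is for zero temperature, and vortices are excluded by the definition of the model. The constant $q_0$ is not explicit. Some restriction on $q$ is necessary, since $\mathcal C_{2\pi}(x)=0$ for $x\ne0$.

The strategy has some resemblance to the work of Mitter and Scoppola [MS] on self-avoiding Lévy walks. They use a supersymmetric measure whose integrals are insensitive to a deformation parameter. They factorize each renormalization group (RG) step by a finite range property, and keep a non-autonomous trajectory in a small ball on all scales. Our argument has analogous steps, carried out by different technical means. Our small parameter is $q$, and factorization takes place on an event of high probability. We do not use their polymer norms.

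In Section 1 we construct the supersymmetric representation, which is of the type introduced by Parisi and Sourlas [PS] and Nicolai [Ni]. It leads to spanning trees. The underlying convex geometry is classical [BHN, Sh], and de Jong and Shokrieh [JS] used spanning trees to compute a second moment for the related lattice of integer flows. A connection between periodic media at depinning and loop-erased walks was found by field theory in [WF].

In Section 2 we prove that the model nearly factorizes across spherical shells. Section 3 bounds the contribution of each scale from above and below. In Section 4 we define the RG map, and in Section 5 we control its trajectory and prove (0.3).

## 1.1 Definitions, model, supersymmetry

Let $\mathbb G$ be the graph obtained by gluing $\mathbb Z^3\setminus\Lambda$ into one vertex $\partial$, regarded as infinitely distant from all sites. Orient its edges arbitrarily, and let $\tau$ be its number of spanning trees. On functions vanishing at $\partial$ we have $-\Delta=\nabla^*\nabla$, with inverse $G_\Lambda$. The Green's function of $\mathbb Z^3$ is $G(z)\sim(4\pi|z|)^{-1}$. Euclidean balls are written $B(v,r)$.

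Constants $c,C$ are positive and absolute, and may change from line to line. *The size $L$ is always taken large after all other parameters have been fixed.*

**Lemma 1.1**: *The field $\rho=-\Delta\varphi$ is uniformly distributed on the polytope $Z=\{\nabla^*J:\ |J_e|\le\frac12\text{ for all }e\}\subset\mathbb R^\Lambda$.*

*Proof*: The class of $\theta$ is uniform in $\mathbb R^\Lambda/\mathbb Z^\Lambda$, and $\varphi$ is its representative of least energy. Hence $\varphi$ is uniform on the set where

$$(\rho,n)\le\tfrac12\|\nabla n\|_2^2\quad\text{for all } n\in\mathbb Z^\Lambda .$$

On the other hand, $Z$ is the set where $(\rho,g)\le\frac12\|\nabla g\|_1$ for all real $g$. The second condition implies the first, because $\|\nabla n\|_1\le\|\nabla n\|_2^2$. Conversely, the first condition with $n=\pm1_S$ gives the second for $g=\pm1_S$. Integrating over the level sets of $g$ gives it in general. ∎

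Let $F(s)=\frac12\tanh s$. For a bosonic field $h\in\mathbb R^\Lambda$ and real edge parameters $w_e$ put

$$N_w(h)=\nabla^*F(\nabla h-w).$$

Introduce Grassmann fields $\psi,\bar\psi$ and the odd derivation $\mathcal Qh=\psi$, $\mathcal Q\psi=0$. Berezin integration is normalized so that the integral of $e^{-(\bar\psi,A\psi)}$ is $\det A$. The next lemma plays the role of Lemma 1.1 of [MS].

**Lemma 1.2**: *For every bounded measurable $\Phi$ and every $w$,*

$$\int dh\,d\bar\psi\,d\psi\ e^{-(\bar\psi,\mathcal QN_w(h))}\,\Phi(N_w(h))=\int_Z\Phi(\rho)\,d\rho. \tag{1.1}$$

*Let $T$ be a uniform spanning tree of $\mathbb G$, and let the $u_e$ be uniform in $(-\frac12,\frac12)$, all independent. Let $T_e$ be the path in $T$ from the tail of $e$ to its head. Then for every $w$ the field $\rho$ has the law of $\nabla^*J^w$, where*

$$J^w_e=F\Big(\sum_{e'\in T_e}\pm\big(F^{-1}(u_{e'})+w_{e'}\big)-w_e\Big) \tag{1.2}$$

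*and the sign records the direction in which $e'$ is traversed.*

*Proof*: $N_w$ is the gradient of $\frac12\sum_e\log\cosh(\nabla_eh-w_e)$. The Hessian $\nabla^*F'\nabla$ is positive definite, so $N_w$ is a diffeomorphism onto an open subset of $Z$. The function differs from $\frac12\|\nabla h\|_1$ by a bounded amount. For $\rho$ in the interior of $Z$ it therefore has a minimum after subtraction of $(\rho,h)$. Thus the image of $N_w$ is the whole interior. The fermionic integral is the Jacobian of $N_w$, which proves (1.1).

By the matrix-tree theorem this Jacobian is $\sum_T\prod_{e\in T}F'(\nabla_eh-w_e)$. In the term $T$ use $u_e=F(\nabla_eh-w_e)$, $e\in T$, as coordinates. That term becomes Lebesgue measure on a unit cube, and $F(\nabla h-w)$ becomes $J^w$. ∎

In particular $Z$ has volume $\tau$. The lemma holds on any finite connected graph.

From now on $J=J^0$. For a function $g$ on the vertices of $\mathbb G$ put

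$$X(g)=\sum_eJ_e\nabla_eg .$$

If $g(\partial)=0$ this is $(\rho,g)$. A linear functional of a uniform point of $Z$ is symmetric and log-concave, so $EX(g)^4\le C(EX(g)^2)^2$ [Bo]. Consequently, with $V=EX(g)^2$,

$$\log E\,e^{iqX(g)}=-\tfrac12q^2V+O(q^4V^2)\qquad\text{if } q^2V\le c. \tag{1.3}$$

## 1.2 Spanning trees and random walks

The *branch* of a vertex is its path to $\partial$ in $T$. We use the following published facts. For (T1)–(T3) see [LP, LL].

**(T1)** Conditioning on the presence or absence of edges gives the uniform spanning tree of the corresponding minor. Given that $T$ contains a subtree $\mathcal F\ni\partial$, the path from a vertex to $\mathcal F$ is the loop erasure of a simple random walk stopped on $\mathcal F$ (Wilson's algorithm).

**(T2)** For $W\subset\Lambda$, the principal minor $\det G_\Lambda[W]$ is $\tau^{-1}$ times the number of spanning trees of $\mathbb G$ with $W$ glued to $\partial$. Give a walk with $n$ vertices, counted with multiplicity, the weight $6^{-n}$. For a simple path $\gamma$ in $\Lambda$, the walks in $\Lambda$ with loop erasure $\gamma$ have total weight $\det G_\Lambda[\gamma]$.

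**(T3)** $P(e\in T)$ is the diagonal entry at $e$ of the orthogonal projection onto gradients. If vertices of a graph are identified, the new uniform spanning tree can be coupled to be a subset of the old one [FM].

**(T4)** As $L\to\infty$, $T$ converges locally in law to a translation invariant spanning tree of $\mathbb Z^3$ [Pe].

**(T5)** For every $\varepsilon>0$ there is $K$ with the following property. Let $r\ge1$ and $|a-b|\le r$. Run independent walks from $a$ and $b$ until they leave $B(a,Kr)$. With probability at least $1-\varepsilon$, the second walk hits the loop erasure of the first inside the ball. This is a special case of the Beurling estimate of Sapozhnikov and Shiraishi [SS, Theorem 3.1].

By (T1), (T3) and (T5), $a$ and $b$ are joined by a tree path inside $B(a,Kr)$ with probability at least $1-\varepsilon$. This holds in every wired domain containing that ball.

We also use the standard gradient estimates for harmonic functions, and the last exit formula [LL]. The latter expresses the probability of hitting $W$ as the potential of a measure on $W$ of mass $\operatorname{Cap}W$. For a killed walk the Green's function is the killed one and the mass is at least $\operatorname{Cap}W$. In particular,

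$$\frac1{|B(v,r)|}\sum_{a\in B(v,r)}P_a(\text{hit }W)\le \frac{C\operatorname{Cap}W}{r}. \tag{1.4}$$

## 1.3 The covariance and the infinite volume limit

Consider connected spanning subgraphs of $\mathbb G$ with exactly two independent cycles. Either the two cycles are edge disjoint, or the cycles form a *theta*: three internally disjoint paths joining two branch points. Let $\tau\,\Theta(z,z')$ be the number of such subgraphs whose theta has branch points $z,z'$.

**Lemma 1.3**: *We have*

$$EX(g)^2=\sum_{\{z,z'\}}\kappa(z,z')\big(g(z)-g(z')\big)^2, \tag{1.5}$$

*where*

$$\kappa(z,z')=\tfrac12\Theta(z,z')+\sum_{e\text{ joining }z,z'}\big(\tfrac14-\tfrac16P(e\in T)\big)\ \ge 0 .$$

*Moreover $\sum_{z'}\kappa(z,z')\le C$ for $z\in\Lambda$.*

*Proof*: The law of $\rho$ does not depend on $w$. Choose $w$ with nonzero circulation around every cycle, multiply it by $\lambda$, and let $\lambda\to\infty$ in (1.2). On $T$ we retain $u_e$. Off $T$ the limit is $s_e/2$, where $s_e$ is the sign of $\sum_{e'\in T_e}\pm w_{e'}-w_e$. Thus

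$$EX(g)^2=\frac1\tau\sum_T\Big[\frac1{12}\sum_{e\in T}(\nabla_eg)^2+\frac14\Big(\sum_{e\notin T}s_e\nabla_eg\Big)^2\Big].$$

The diagonal terms give the second part of $\kappa$. Group the terms with $e\ne e'$ according to the subgraph $T\cup\{e,e'\}$.

If its cycles are edge disjoint, $e$ runs over one cycle and $e'$ over the other. Each of these sums is, up to sign, the circulation of $\nabla g$, and vanishes.

For a theta with paths $P_1,P_2,P_3$, orient the paths from $z$ to $z'$. If $e\in P_i$, $e'\in P_j$ and $k$ is the third index, then $s_e=\operatorname{sign}(w(P_k)-w(P_i))$, and similarly for $e'$. The sum over unordered pairs $\{e,e'\}$ is

$$\big(g(z)-g(z')\big)^2\sum_k\operatorname{sign}\big(w(P_k)-w(P_i)\big)\operatorname{sign}\big(w(P_k)-w(P_j)\big).$$

The last sum is $1-1+1=1$. This proves (1.5).

Finally, deleting two of the three theta edges at $z$ leaves a spanning tree. Each tree arises in at most $\binom62$ ways, so $\sum_{z'}\Theta(z,z')\le15$. ∎

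Fix $x\ne y$ and put

$$R=|x-y|,\qquad f(z)=G(z-x)-G(z-y),\qquad f(\partial)=0 .$$

The difference $\varphi_x-\varphi_y$ has the law of $X(f_\Lambda)$, where $f_\Lambda=G_\Lambda(x,\cdot)-G_\Lambda(y,\cdot)$. The gradient estimate in the first variable gives $|f_\Lambda(z)|\le C_{x,y}(1+|z|)^{-2}$. Hence $f_\Lambda\to f$ in $\ell^2$. By Lemma 1.3, $EX(g)^2\le C\|g\|_2^2$ when $g(\partial)=0$. For finitely supported $g$, the law of $X(g)$ converges by (1.2) and (T4).

It follows, using the fourth moment bound for $\sigma^2$, that the limits (0.2) exist, depend only on $x-y$, and are given by

$$\mathcal C_q(x-y)=\lim_{L\to\infty} E\,e^{iqX(f)},\qquad \sigma^2(x-y)=\lim_{L\to\infty} EX(f)^2. \tag{1.6}$$

## 2. SHELLS, MIXING AND FACTORIZATION

Let $K$ be large and $r\ge K^3$. The *shell* with centre $v$ and radius $r$ is

$$A=\{z:\ r/2\le|z-v|\le2r\}.$$

Let $M$ be the set of edges with both ends in $\{r/K\le|z-v|\le Kr\}$. Define $M^+$ in the same way with $K^2$ in place of $K$. An edge not in $M$ is *inner* or *outer* according to the side of $M$ on which it lies.

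The *configuration* on a set of edges is the family of pairs $(1_{e\in T},u_e)$. Let $\omega$ be the configuration on $M$. We say that the shell is *sealed* if all vertices of $A$ are connected in $T\cap M$. This event depends only on $\omega$, and it is loosely analogous to the finite range property of [MS].

**Lemma 2.1 (factorization)**: *Suppose that the shell is sealed.*

*1. Given $\omega$, the inner and outer configurations are independent.*

*2. If both ends of $e$ satisfy $|z-v|\le2r$, then $T_e$ has no outer edge. If both satisfy $|z-v|\ge r/2$, then $T_e$ has no inner edge.*

*Proof*: Contract $T\cap M$ and delete the rest of $M$. A component of $T\cap M$ which touches both an inner and an outer edge meets $A$, so there is at most one such component. In the minor, inner and outer edges therefore share at most one vertex. Its spanning trees are exactly the unions of a spanning tree of each side, which proves part 1.

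A path violating part 2 would contain a subpath which joins two vertices of $A$ and leaves $M$. These vertices are also joined within $M$, so $T$ would contain a cycle. ∎

For a complex measure we write $\|\mu\|=\sup_{|\Phi|\le1}|\mu(\Phi)|$.

**Lemma 2.2 (mixing)**: *The conditional law of $\omega$, given any configuration off $M^+$, differs from its unconditional law by at most $C/K$ in norm.*

*Proof*: The $u_e$ are independent and can be ignored. Given the configuration off $M^+$, the set $T\cap M^+$ is the uniform spanning tree of the annulus $M^+$ with some boundary vertices identified. By (T3) it contains the wired tree, for which all boundary vertices are identified. Also by (T3), its edge probabilities are at most those of the free tree. Hence it agrees with the wired tree on $M$ except with probability at most

$$\sum_{e\in M}\big(P^{\rm free}(e\in T)-P^{\rm wired}(e\in T)\big)=\sum_{e\in M}\ \sup_g|\nabla_eg|^2. \tag{2.1}$$

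The supremum is over functions $g$ harmonic in the interior of the annulus, with $\|\nabla g\|_2=1$. Indeed, the difference of the two projections in (T3) projects onto the gradients of such functions.

Take $v=0$, $r_1=r/K^2$ and $r_2=K^2r/4$. The gradient of $g$ is harmonic, so $|\nabla g|\le Cr_i^{-3/2}$ near the layer $2r_i\le|z|\le3r_i$. Use a smooth cutoff in each layer to interpolate between $g$ and one of its values in that layer. This gives a function $\tilde g$ on $\mathbb Z^3$ which equals $g$ between the layers, and is constant inside the first and outside the second.

We have $|\Delta\tilde g|\le Cr_i^{-5/2}$ within distance 1 of the layers, and $\Delta\tilde g=0$ elsewhere. Since $\nabla\tilde g=\nabla G*(-\Delta\tilde g)$, an edge $e\in M$ at $z$ satisfies

$$|\nabla_eg|\le C\big(r_1^{1/2}|z|^{-2}+r_2^{-3/2}\big).$$

Thus (2.1) is at most $C(r_1K/r+(Kr/r_2)^3)\le C/K$. Every conditional law is within $C/K$ of the wired law, and so is their average. ∎

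**Lemma 2.3**: *For every $\varepsilon>0$, all sufficiently large $K$ and all $r\ge K^3$, the shell is sealed with probability at least $1-\varepsilon$.*

*Remark*: The use of successively finer nets below is due to Schramm [Sc]. For its use in three dimensions see [ACHS].

*Proof*:

1\. By (T5) we can fix $K_0$ as follows. For any ball $D=B(v',s)$ with $s\ge1$, two points of $D$ are joined inside $D^+=B(v',K_0s)$, in the wired tree of $D^+$, with probability at least $3/4$.

For a subtree $\mathcal F\ni\partial$, let $\alpha(\mathcal F)$ be the probability that a walk from a uniform point of $D$ hits $\mathcal F\cap D^+$. Call $\mathcal F$ *thick at $D$* if $\alpha(\mathcal F)\ge1/8$. In that case $\operatorname{Cap}(\mathcal F\cap D^+)\ge cs$ by (1.4). By the last exit formula, a walk from any point of $D$ then hits $\mathcal F$ before leaving $B(v',2K_0s)$ with probability at least some $c_0>0$.

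Suppose that $\mathcal F$ is not thick, and condition on $\mathcal F\subset T$. Let $a,b$ be independent uniform points of $D$. By (T3), $T$ contains the tree obtained by wiring both $\mathcal F$ and the complement of $D^+$. Start Wilson's algorithm for that tree from $a$ and $b$. It agrees with the algorithm in $D^+$ unless one of the two walks hits $\mathcal F\cap D^+$, which has probability less than $1/4$. So $a$ and $b$ are joined in $T$ inside $D^+$ with probability at least $1/2$.

Let $\mathcal F'$ be the union of $\mathcal F$ and the branch of $a$. On the last event, the branch of $b$ first meets $\mathcal F'$ in $D^+$. Hence $E\alpha(\mathcal F')\ge1/2$, and $\mathcal F'$ is thick with probability at least $3/8$. By iteration, the union of the branches of $k$ independent uniform points of $D$ is thick except with probability $(5/8)^k$.

2\. Put $s_j=2^{-j}r$ and $d_j=C_1j^2s_j$, where $C_1=2K_0+3$. Let $A_j$ be the set of sites within distance $2\sum_{i\ge j}d_i$ of $A$. Let $j_1$ be the last index with $s_j\ge1$, and let $j_0$ be large.

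For $j_0\le j\le j_1$, cover $A_j$ by at most $C8^j$ balls of radius $s_j$ centred in $A_j$, and choose $j^2$ uniform points in each ball. These are the points of level $j$. The points of level $j_1+1$ are all the vertices of $A$. Let $\mathcal F_j$ be the union of the branches of the points of levels at most $j$.

By step 1, $\mathcal F_j$ is thick at every ball of level $j$, except with probability $C8^j(5/8)^{j^2}$. Suppose that it is. A walk from a point of level $j+1$ stays in $A_j$ until it has moved a distance $d_j$. By the strong Markov property, it moves that far without hitting $\mathcal F_j$ with probability at most $(1-c_0)^{j^2}$.

Sum these bounds over points and levels, and choose $j_0$ large depending on $\varepsilon$. With probability at least $1-\varepsilon/2$, all edges of $\mathcal F_{j_1+1}\setminus\mathcal F_{j_0}$ lie in $A'=\{r/4\le|z-v|\le3r\}$. Every vertex of $A$ is then joined within $A'$ to a vertex of $\mathcal F_{j_0}$.

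3\. The points of level $j_0$ lie in $A'$, and their number is bounded in terms of $\varepsilon$. For large $K$ the following hold with probability at least $1-\varepsilon/2$:

- any two of these points are joined inside $B(v,Kr)$;
- none of their branches meets $B(v,r/K)$;
- none of their branches returns to $A'$ after leaving $B(v,Kr)$.

The first statement follows from (T5). The other two fail for a given branch with probability $O(1/K)$, by the corresponding estimates for the walk. Together they connect all vertices of $\mathcal F_{j_0}\cap A'$ within $M$. With step 2, this seals the shell. ∎

## 3. ESTIMATES

We separate scales by the level sets of $f$, whose values lie in $I_*=[-G(0),G(0)]$. For an interval $I=[s,t]\subset I_*$ define

$$X_I=X\big((f\vee s)\wedge t\big),\qquad \|I\|=\int_I\frac{du}{|u|+1/R}.$$

Both are additive in $I$, and $X_{I_*}=X(f)$. The length $\|I\|$ counts scales. In particular $\|I_*\|$ is comparable to $\log(1+R)$.

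To a level $t\neq0$ we attach the shell $A_t$ of radius $r_t=(4\pi|t|)^{-1}$. It is centred at $x$ if $t>0$ and at $y$ if $t<0$. Call $t$ *admissible* if $r_0\le r_t\le R/100$, where $r_0$ is a large constant. For admissible $t>0$ the asymptotics of $G$ give

$$f(z)>t\ \text{ if } |z-x|\le r_t/2+1,\qquad f(z)<t\ \text{ if } |z-x|\ge2r_t-1. \tag{3.1}$$

The symmetric statement holds near $y$ for $t<0$.

**Theorem 3.1**: *For all intervals $I,I'\subset I_*$ with disjoint interiors,*

$$c\|I\|-C\le EX_I^2\le C(1+\|I\|),\qquad 0\le EX_IX_{I'}\le C. \tag{3.2}$$

Thus the strength of the disorder per scale stays bounded, and bounded away from zero. The theorem follows from the next four lemmas.

**Lemma 3.2**: *If $r\ge1$ and $B(z,r)\subset\Lambda$, then*

$$\sum_{|z'-z|>r}\kappa(z,z')\le\frac Cr,\qquad \sum_{z'}\kappa(z,z')\min\Big(1,\frac{|z-z'|^2}{r^2}\Big)\le\frac Cr. \tag{3.3}$$

*Proof*: The second bound follows from the first and Lemma 1.3 by dyadic summation. For the first we may assume that $r$ is large.

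Delete two theta edges at $z$, as in Lemma 1.3. If $|z'-z|>r$, then in the resulting tree $z$ and two of its neighbours are pairwise not joined inside $B(z,r)$. It suffices to show that this event has probability $p_r\le C/r$.

Let $U=B(0,r/2)$ and $D=B(0,r/4)$. For $v\in D$ apply (T3) to the ball $B(z-v,r/2)$. It shows that $p_r$ is at most the probability that $v$ and two of its neighbours have disjoint branches in the wired tree of $U$. Adding the two edges at $v$ then produces a theta with branch points $v,\partial$. Writing $\Theta_U$ for $\Theta$ in this wired graph, we obtain

$$|D|\,p_r\le3\sum_{v\in D}\Theta_U(v,\partial). \tag{3.4}$$

Such a theta consists of a path $\gamma$ from $\partial$ to $\partial$, and a path $\gamma'$ from $\partial$ to a vertex of $\gamma\cap D$. Identify these paths with their sets of interior vertices. By (T2) the contribution of the theta is

$$\det G_U[\gamma\cup\gamma']=\det G_U[\gamma]\,\det G_{U\setminus\gamma}[\gamma'].$$

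Let $\mathcal I$ be the sum, over the edges at $\partial$, of the probability that a walk from the inner end hits $D$ before $\partial$. Interpret the determinants as weights of walks, by (T2). For fixed $\gamma$, the sum of the second factor over $\gamma'$ is at most $\mathcal I$. The sum of the first factor over paths $\gamma$ meeting $D$ is also at most $\mathcal I$.

Now $\mathcal I$ is the effective conductance between $D$ and $\partial$, so $\mathcal I\le Cr$. Hence (3.4) gives $p_r\le Cr^2/r^3$. ∎

**Lemma 3.3**: *We have $EX_I^2\le C$ if $\|I\|\le1$. For every $t\in I_*$, we have $E[X(f\wedge t)X(f\vee t)]\le C$.*

*Proof*: By the symmetry between $x$ and $y$, assume that $t\ge0$. By (1.5) it suffices to show, for $s\le t$ with $\|[s,t]\|\le1$, that

$$\sum_{\{z,z'\}}\kappa(z,z')\,|f(z)-f(z')|\,|f(z)\wedge t-f(z')\wedge t|\ 1_{f(z)\vee f(z')>s}\le C. \tag{3.5}$$

Put $d(z)=1+\min(|z-x|,|z-y|)$ and $b(z)=\min(d(z)^{-1},Rd(z)^{-2})$. Order each pair so that $d(z)\le d(z')$. The estimates for $G$ and its differences give $|f|\le Cb$ and

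$$|f(z)-f(z')|\le Cb(z)\min\big(1,|z-z'|/d(z)\big).$$

By (3.3), a site $z$ with $d(z)\le R^2$ contributes at most $Cb(z)^2/d(z)$ to (3.5). By Lemma 1.3, any other site contributes at most $Cb(z)^2$. Each dyadic range of $d(z)$ below $R$ therefore contributes $O(1)$, and so does the whole range $d(z)\ge R$.

Let $r=(t+1/R)^{-1}\le R$, and let $c_1$ be a small constant. Consider first the sites with $d(z)\ge c_1r$. If $t\le10/R$, then $r$ is comparable to $R$. Otherwise $s\ge1/(4r)$, and the indicator forces $d(z)\le Cr$. In both cases these sites contribute $O(1)$.

Now let $d(z)<c_1r$. For small $c_1$ we then have $f>t$ on $B(x,2c_1r)$, and $f<-2/R\le s$ on $B(y,2c_1R)$. By (3.3), the pairs with $|z-z'|\ge c_1R$ contribute at most

$$\frac CR\sum_{d(z)<c_1r}d(z)^{-2}\le C .$$

Any other nonzero term has $z$ near $x$ and $c_1r\le|z-z'|<c_1R$. For such a term $f(z')\ge-C/R$, so the second difference in (3.5) is at most $C/r$. These terms contribute at most

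$$\frac C{r^2}\sum_{d(z)<c_1r}d(z)^{-1}\le C. \qquad ∎$$

For the lower bound, consider spanning forests of $\mathbb G$ with two components. Let $S$ be the component not containing $\partial$, and let $\langle\cdot\rangle$ denote $\tau^{-1}$ times the sum over these forests. The matrix-tree theorem gives

$$\langle1_{a\in S}1_{b\in S}\rangle=G_\Lambda(a,b). \tag{3.6}$$

**Lemma 3.4**: *Let $g\ne0$, $g(\partial)=0$, and put $\chi=-\Delta g$, $\chi(S)=\sum_{z\in S}\chi(z)$. Then*

$$EX(g)^2\ \ge\ \frac{\langle\chi(S)^4\rangle}{12\langle\chi(S)^2\rangle}\ \ge\ \frac1{12}\Big(\frac{\langle|\chi(S)|^3\rangle}{\langle\chi(S)^2\rangle}\Big)^2. \tag{3.7}$$

*Proof*: The facets of $Z$ have outer normals $\pm1_S$, where $S$ and its complement are connected. They are the sets $\pm\frac12(-\Delta1_S)+Z_S$, where $Z_S$ is defined like $Z$ but with $J=0$ on the edges leaving $S$.

Dropping one coordinate in $S$ maps $Z_S$ onto the product of the polytopes of $S$ and of its complement. By Lemma 1.2, the area of $Z_S$ divided by $\|1_S\|_2$ is therefore the number of forests with component $S$.

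Apply the divergence theorem on $Z$ to the vector field $(\rho,g)^3\chi$. Its divergence is $3(\rho,g)^2(g,\chi)$, and $(g,\chi)=\langle\chi(S)^2\rangle$ by (3.6). At corresponding points of two opposite facets, $(\rho,g)$ takes values $a\pm b/2$ with $b=\chi(S)$. Their joint contribution to the flux is governed by

$$b\big[(a+b/2)^3-(a-b/2)^3\big]=3a^2b^2+b^4/4\ge b^4/4 .$$

This gives the first inequality. The second is the Cauchy–Schwarz inequality. ∎

**Lemma 3.5**: *There is a constant $K_1>1$ such that $EX_{[s,t]}^2\ge c$ whenever $t>0$ and $s=t/K_1$ are admissible.*

*Proof*: The function $(f-t)_+$ has finite support and is subharmonic away from $x$. By (3.1),

$$-\Delta(f-t)_+=\delta_x-\pi_t$$

for a probability measure $\pi_t$ on $A_t$. Its potential is

$$G\pi_t=\min\big(G(\cdot-x),\ t+G(\cdot-y)\big).$$

With $r=r_t$, this is at most $C/r$ on $A_t$ and at least $c/r$ on $B(x,4r)$. In particular, by (3.6),

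$$\langle\pi_t(S)^3\rangle\le\langle\pi_t(S)^2\rangle\le(\pi_t,G\pi_t)\le Ct. \tag{3.8}$$

We claim that

$$\langle\pi_t(S)^3\rangle\ge ct. \tag{3.9}$$

Granting this, apply (3.7) to $g=(f-s)_+-(f-t)_+$, for which $\chi=\pi_t-\pi_s$. For large $K_1$, Minkowski's inequality gives $\langle|\chi(S)|^3\rangle\ge ct$ and $\langle\chi(S)^2\rangle\le Ct$. The lemma follows.

It remains to prove (3.9). By the last bound in (3.8), there is a constant $c_2\in(0,1)$ such that the pairs with $|a-b|\ge c_2r$ have $\pi_t\otimes\pi_t$ measure at least $1/2$. Fix such a pair.

Forests with $a\in S$ are the spanning trees of $\mathbb G$ with $a$ glued to $\partial$. Their total weight is $G_\Lambda(a,a)\ge c$. Let $P^a$ be the normalized law. Under $P^a$ the branch of $b$ ends at $a$ with probability at least $c/r$.

Let $D=B(b,c_2r/8)$, and let $\gamma$ be the branch of $b$ up to its first vertex outside $D$. By (T2), the probability of a given $\gamma$ under the original law $P$ is

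$$\det G_\Lambda[\gamma]\sum_{z\sim{\rm tip}(\gamma)}P_z(\text{hit }\partial\text{ before }\gamma).$$

The $P^a$ probability that the branch begins with $\gamma$ and ends at $a$ has the same form. The determinant is replaced by the smaller one for $\Lambda\setminus\{a\}$, and the walk must hit $a$ before $\gamma\cup\{\partial\}$.

In both cases the walk must first leave $B(b,c_2r/4)$ without hitting $\gamma$. From there it hits $a$ with probability at most $C/r$, whereas it reaches $\partial$ before $\gamma$ with probability at least $c$. Hence

$$P^a(\gamma,\ b\in S)\le\frac Cr\,P(\gamma). \tag{3.10}$$

Let $\varepsilon>0$. By (T5) there is $c_3=c_3(\varepsilon)$ such that each $b'\in B(b,c_3r)$ is joined to $b$ inside $D$ with $P$ probability at least $1-\varepsilon$. On that event the branch of $b'$ meets $\gamma$. By (T1), Markov's inequality and (1.4),

$$P\big(\operatorname{Cap}\gamma<c\,c_3r\big)\le2\varepsilon .$$

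Fix $\varepsilon$ small and use (3.10). We obtain

$$P^a\big(b\in S,\ \operatorname{Cap}\gamma\ge cr\big)\ge c/r .$$

Given such a branch, a point with law $\pi_t$ belongs to $S$ if its walk hits $\gamma$ before $\partial$. By the last exit formula this has probability at least $\operatorname{Cap}\gamma\cdot\min_\gamma G_\Lambda\pi_t\ge c$. Integrating over $a$ and $b$ proves (3.9). ∎

*Proof of Theorem 3.1*: All the truncations are nondecreasing functions of $f$, so their covariances are nonnegative by (1.5). If $t$ separates $I$ from $I'$, then

$$EX_IX_{I'}\le E[X(f\wedge t)X(f\vee t)]\le C .$$

Split $I$ into at most $1+\|I\|$ intervals of length at most 1. Each has bounded variance, and bounded covariance with the union of those above it. This gives the upper bound.

The levels which are not admissible have bounded total length. So $I$ contains at least $c\|I\|-C$ disjoint intervals to which Lemma 3.5, or its mirror image near $y$, applies. Positivity of the covariances gives the lower bound. ∎

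## 4. THE RG MAP

We choose the parameters in the following order. First $\delta>0$ is small, and $\eta=\delta^2$. Next $\varepsilon$ is a small constant multiple of $\eta^2$. Then $K$ is so large that the errors in Lemmas 2.2 and 2.3 are at most $\varepsilon$. Finally $q\ne0$ is sufficiently small depending on $\delta$ and $K$. None of these choices depends on $x,y$. One RG step will cover about

$$\ell=\delta/q^2$$

scales.

Assume in this section that $\|I_*\|\ge3\ell$. Divide $I_*$, from top to bottom, into an odd number of intervals $I_0,\dots,I_n$ of equal length in $[\ell,2\ell]$. Let $t_1>\dots>t_n$ be the division points. Their radii lie between $ce^{\ell}$ and $CRe^{-\ell/2}$, and successive concentric radii have ratio at least $e^\ell$. For small $q$, the levels $t_j$ and $K^{\pm4}t_j$ are therefore admissible, and Section 2 applies to their shells.

Attach the index $j$ to the objects $M$, $M^+$, $\omega$ of the shell $A_{t_j}$. The sets $M_j^+$ are disjoint, and they separate $x$ from $y$ in the order $1,\dots,n$. Let $\nu_j$ be the law of $\omega_j$. Let $\mathcal P_j$ be the $\sigma$-field generated by $\omega_j$ and the configuration on the side of $M_j$ containing $x$. We take $\omega_0$, $\omega_{n+1}$ and $\mathcal P_0$ to be trivial.

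Define

$$\beta_j=E\,e^{iqX_{I_j}},\qquad W_j=\beta_j^{-1}e^{iqX_{I_j}},\qquad b_j=E[W_j\mid\omega_j,\omega_{j+1}].$$

By Theorem 3.1, $q^2EX_{I_j}^2\le C\delta$. Hence (1.3) gives

$$\log\beta_j=-\tfrac12q^2EX_{I_j}^2+O(\delta^2),\qquad |W_j|\le2. \tag{4.1}$$

**Lemma 4.1**: *$E|b_j-1|\le\eta^2$ for $0\le j\le n$.*

*Proof*: Move each endpoint of $I_j$ which is a division point into the interior of $I_j$, by multiplying it by $K^4$ or $K^{-4}$. Call the resulting interval $I'_j$. Theorem 3.1 gives

$$E(X_{I_j}-X_{I'_j})^2\le C\log K .$$

With probability at least $1-2\varepsilon$, the shells at the moved endpoints are sealed. On that event, by (3.1) and Lemma 2.1, the path $T_e$ avoids $M_j^+\cup M_{j+1}^+$ for every edge $e$ contributing to $X_{I'_j}$. By (1.2), $X_{I'_j}$ then coincides with a function $Y$ of the configuration off $M_j^+\cup M_{j+1}^+$.

Apply Lemma 2.2 first to $\omega_j$ and then to $\omega_{j+1}$. For every function $\Phi(\omega_j,\omega_{j+1})$ bounded by 1 we get

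$$\big|E[e^{iqY}\Phi]-Ee^{iqY}\,E\Phi\big|\le4\varepsilon .$$

Combining these estimates gives

$$E|b_j-1|\le C\big(\varepsilon+|q|\sqrt{\log K}\big).$$

This is at most $\eta^2$ by the choice of $\varepsilon$ and $q$. ∎

For $1\le j\le n$, let $\mathcal R_j$ be the event that the $j$th shell is sealed and

$$E\big[\,|b_j-1|\ \big|\ \omega_j\big]\le\eta. \tag{4.2}$$

It depends only on $\omega_j$. Let $\mathcal R_0$ and $\mathcal R_{n+1}$ be the certain event, and note that (4.2) holds for $j=0$. Lemmas 2.3 and 4.1 give $P(\mathcal R_j^c)\le2\eta$. Lemma 2.2 then gives

$$P(\mathcal R_j^c\mid\mathcal P_{j-1})\le3\eta. \tag{4.3}$$

The coordinates of the RG trajectory are the complex measures

$$\mu_j(\Phi)=E\big[W_0\cdots W_{j-1}\,1_{\mathcal R_j}\,\Phi(\omega_j)\big],\qquad 0\le j\le n+1 .$$

Let $m_j=\mu_j(1)$. Then $m_0=1$ and

$$E\,e^{iqX(f)}=m_{n+1}\prod_{j=0}^n\beta_j. \tag{4.4}$$

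**Proposition 4.2**: *There are complex kernels $\mathcal K_{ij}$ such that*

$$\mu_j=\sum_{i=0}^{j-1}\mu_i\mathcal K_{ij}, \tag{4.5}$$

*and, for almost every value $\omega$ of $\omega_i$ in $\mathcal R_i$,*

$$\|\mathcal K_{i,i+1}(\omega,\cdot)-\nu_{i+1}\|\le5\eta,\qquad \|\mathcal K_{ij}(\omega,\cdot)\|\le2^{j-i}(3\eta)^{j-i-1}. \tag{4.6}$$

*Proof*: Set

$$\mathcal K_{ij}(\omega,\Phi)=E\Big[W_i\cdots W_{j-1}\prod_{i<k<j}1_{\mathcal R_k^c}\ 1_{\mathcal R_j}\Phi(\omega_j)\ \Big|\ \omega_i=\omega\Big].$$

In the definition of $\mu_j$, decompose according to the last $i<j$ for which $\mathcal R_i$ occurs. The term $i=0$ is $\mu_0\mathcal K_{0j}$. If $i\ge1$, the $i$th shell is sealed. By (3.1) and part 2 of Lemma 2.1, the product $W_0\cdots W_{i-1}$ is then determined by $\mathcal P_i$. The remaining factors are determined by $\omega_i$ and the configuration on the side containing $y$. Part 1 of Lemma 2.1 now gives (4.5).

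The second bound in (4.6) follows from $|W_k|\le2$ and repeated use of (4.3). For the first, write

$$\mathcal K_{i,i+1}(\omega,\Phi)=E\big[b_i\,1_{\mathcal R_{i+1}}\Phi(\omega_{i+1})\mid\omega_i=\omega\big].$$

Replacing $b_i$ by 1 costs at most $\eta$, by (4.2). Removing the indicator costs at most $3\eta$, by (4.3). Removing the conditioning costs at most $\eta$, by Lemma 2.2. ∎

## 5. THE GLOBAL TRAJECTORY AND QUASI-LONG-RANGE ORDER

The map (4.5) is not autonomous, since each $\mu_j$ lives on a different space. We show that the trajectory stays close to the ray through $\nu_j$. The error is measured relative to the current mass. This is what allows us to evaluate an exponentially small oscillatory integral.

**Theorem 5.1**: *Let $\eta\le1/330$. Then for $1\le j\le n+1$,*

$$\|\mu_j-m_{j-1}\nu_j\|\le110\,\eta\,|m_{j-1}|. \tag{5.1}$$

*Consequently $m_{n+1}\ne0$ and $\big|\log|m_{n+1}|\big|\le C\eta(n+1)$.*

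*Proof*: Since $110\eta\le1/3$, the bound (5.1) at an index $i$ implies

$$|m_i-m_{i-1}|\le110\,\eta\,|m_{i-1}|,\qquad |m_{i-1}|\le2|m_i|,\qquad \|\mu_i\|\le2|m_i|. \tag{5.2}$$

The last inequality also holds for $i=0$.

Suppose that (5.1) holds at all indices below $j$. By (5.2), $\|\mu_{j-1-k}\|\le2^{k+1}|m_{j-1}|$ for $0\le k\le j-1$. Proposition 4.2 therefore gives

$$\begin{aligned}\|\mu_j-m_{j-1}\nu_j\|&\le5\eta\|\mu_{j-1}\|+\sum_{k=1}^{j-1}2^{k+1}(3\eta)^k\|\mu_{j-1-k}\|\\&\le\Big(10\eta+4\sum_{k\ge1}(12\eta)^k\Big)|m_{j-1}|\ \le\ 110\,\eta\,|m_{j-1}|.\end{aligned}$$

This proves (5.1) by induction. The last assertion follows from the first inequality in (5.2). ∎

**Theorem 5.2**: *For every $\delta>0$ there is $q_0(\delta)>0$ such that, for all $|q|\le q_0(\delta)$ and all $x\in\mathbb Z^3$,*

$$\mathcal C_q(x)>0,\qquad \big|\log\mathcal C_q(x)+\tfrac12q^2\sigma^2(x)\big|\le\delta\,q^2\sigma^2(x). \tag{5.3}$$

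*Moreover there are constants $q_0,c,C>0$ such that*

$$(1+|x|)^{-Cq^2}\le\mathcal C_q(x)\le(1+|x|)^{-cq^2}\qquad\text{for all } x\in\mathbb Z^3,\ |q|\le q_0 .$$

*Proof*: Fix $x\ne y$, choose the parameters as in Section 4, and put $V=EX(f)^2$. We first show that

$$\Big|\log\big|Ee^{iqX(f)}\big|+\tfrac12q^2V\Big|\le C\delta\,q^2V. \tag{5.4}$$

If $\|I_*\|<3\ell$, then $q^2V\le C\delta$ by Theorem 3.1, and (5.4) follows from (1.3).

Otherwise Theorem 3.1 gives

$$V=\sum_{j=0}^nEX_{I_j}^2+O(n),\qquad q^2V\ge c\,\delta\,(n+1).$$

For the first relation, apply the covariance bound to each $I_j$ and the union of the intervals above it. By (4.1), (4.4) and Theorem 5.1, the left side of (5.4) is at most

$$C(n+1)(\delta^2+\eta+q^2).$$

Since $\eta=\delta^2$ and we may assume $|q|\le\delta$, this proves (5.4).

Let $L\to\infty$ using (1.6), and rename $C\delta$ as $\delta$. We obtain the estimate in (5.3) for $|\mathcal C_q|$. In particular $\mathcal C_q(x-y)$ has no zero for $|q|\le q_0(\delta)$. It is the characteristic function of a symmetric law, so it is real, continuous in $q$, and equal to 1 at $q=0$. It is therefore positive, which proves (5.3).

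Finally, $\varphi_x-\varphi_y$ is uniform modulo 1, so $\sigma^2(x-y)\ge1/12$. Together with Theorem 3.1, this shows that $\sigma^2(x-y)$ is comparable to $\log(1+R)$. The power law bounds follow from (5.3) with $\delta=1/4$. ∎

**Corollary 5.3**: *For all sufficiently large $p$, the correlation $\mathcal C=\mathcal C_{2\pi/p}$ of the spins $e^{2\pi i\varphi_z/p}$ satisfies*

$$\lim_{|x|\to\infty}\mathcal C(x)=0,\qquad \sum_{|x|\le r}\mathcal C(x)\ge c\,r^{3-C/p^2}\quad(r\ge1).$$

*Its structure factor $\mathcal S$, defined by $\mathcal C(x)=\int e^{ik\cdot x}\,\mathcal S(dk)$, satisfies*

$$c\,s^{C/p^2}\le\mathcal S(\{|k|\le s\})\le C\,s^{c/p^2}\qquad(0<s\le1).$$

*Proof*: The first two statements are immediate from Theorem 5.2. For the last, integrate against $\mathcal S$ a product of three triangular bumps of width comparable to $s$. Its Fourier coefficients are nonnegative and have bounded sum. They are $O(s^3)$ everywhere, and at least $cs^3$ for $|x|\le c/s$. Now apply the two power law bounds. ∎

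Thus for large $p$ the ground state has no long range order and infinite susceptibility. Its structure factor has no atom at the origin, but the mean density on small balls around the origin diverges as a power. This is the algebraic peak from which the Bragg glass takes its name.
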